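\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Mm}{\mathcal M^-}
\newcommand{\Th}{\underline\Theta}
\newcommand{\ep}{\varepsilon^{\mathrm{par}}}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\cF}{\mathcal F}
\newcommand{\cD}{\mathcal D}
\newcommand{\cK}{\mathcal K}
\newcommand{\ba}{\mathbf a}
\newcommand{\bb}{\mathbf b}
\newcommand{\bc}{\mathbf c}

\title[Parabolic Hessian integrability and non-uniqueness]
{Sharp Hessian integrability and non-uniqueness for uniformly parabolic equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K10, 35K55, 35B65, 35A02, 60J60}
\keywords{Hessian integrability, viscosity supersolutions, contact sets, laminates, martingale problem}

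\begin{document}

\begin{abstract}
We determine how the one-sided Hessian estimate for uniformly parabolic supersolutions depends on the ellipticity ratio $\kappa$. In every space dimension $n$, the optimal exponent is comparable to
\[
 \kappa^{-n^2/(n+1)}.
\]
On the line it equals $2/(1+\sqrt\kappa)$. In the plane we compute it for every $\kappa$. It coincides with the elliptic value $2/(\kappa+1)$ exactly when $\kappa\le\kappa_*\approx69.1$, and it is asymptotic to $24\kappa^{-4/3}$.

The space--time laminates behind the upper bounds also show that the uniqueness theory for planar elliptic equations has no parabolic counterpart. We construct uniformly elliptic, measurable, time-dependent coefficients in $\R^2$ for which the martingale problem and the Cauchy problem each have more than one solution. This decides the case between the classical uniqueness theorems and Nadirashvili's three-dimensional counterexample.
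\end{abstract}

\maketitle

\section{Introduction}

\subsection{The parabolic exponent problem}

Lin \cite{Lin} and Caffarelli \cite{Caffarelli} showed that the second derivatives of solutions of uniformly elliptic equations are integrable to a small power. Armstrong, Silvestre, and Smart \cite{ASS} related this power to the size of singular sets, and conjectured that for planar supersolutions it equals $2/(\kappa+1)$, where $\kappa=\Lambda/\lambda$. After work of Le \cite{Le} and Mooney \cite{Mooney}, Nascimento and Teixeira \cite{NT} proved the conjecture. In dimension $n$ their lower bound has order $\kappa^{-(n-1)}$.

The parabolic estimate goes back to Wang \cite{Wang}, and Daniel \cite{Daniel} used it to prove partial regularity. Sen \cite{Sen} recently improved its dependence on $\kappa$ by a global envelope argument. To our knowledge, the correct power of $\kappa$ had not been identified in any dimension.

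We rescale time so that $\lambda=1$, write $Q_r=B_r\times(-r^2,0]\subset\R^{n+1}$, and consider viscosity supersolutions $u\in C(\overline Q_1)$ of
\begin{equation}\label{eq:super}
 u_t-\Mm(D^2u)\ge0,\qquad
 \Mm(M)=\sum_{\mu_i(M)>0}\mu_i(M)+\kappa\sum_{\mu_i(M)<0}\mu_i(M).
\end{equation}
Let $\Th(u)(x,t)$ be the infimum of all $A\ge0$ such that, for some $\zeta\in\R^n$,
\[
 u(y,s)\ge u(x,t)+\zeta\cdot(y-x)-A\big(\tfrac12|y-x|^2+t-s\big)
 \quad\text{for }(y,s)\in Q_1,\ s\le t.
\]
By \eqref{eq:super}, $|u_t|+|D^2u|\le C\Th(u)$ wherever $u$ is twice differentiable. Denote by $\mathsf E_q$ the estimate
\[
 \int_{Q_{1/2}}\Th(u)^q\le C(n,\kappa,q)\,\|u\|_{L^\infty(Q_1)}^q
 \quad\text{for all such }u,
\]
and let $\ep_n(\kappa)$ be the supremum of the $q>0$ for which it holds.

\subsection{What the time variable changes}

A parabolic test paraboloid has two openings, $b$ in space and $\beta b$ in time. The ratio $\beta$ does not affect the validity of $\mathsf E_q$, but it enters the Jacobian of the contact map,
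\[
 \Big(1-\frac{u_t}{\beta b}\Big)\det\Big(I+\frac{D^2u}{b}\Big).
\]
This Jacobian can be large in two ways. If $D^2u\ge0$, it can have size $\beta^n$. If $D^2u$ has a negative eigenvalue, it can have size $\kappa^n/\beta$. The two balance at $\beta=\kappa^{n/(n+1)}$. We show that this balance is optimal by building supersolutions that alternate between the two configurations.

\subsection{The sharp order and the exact values in low dimensions}

\begin{theorem}[Sharp order]\label{thm:order}
For every $n\ge1$ there is $C_n$ such that, for all $\kappa\ge1$,
\[
 (n+2)^{-n}\,\kappa^{-\frac{n^2}{n+1}}\le\ep_n(\kappa)\le C_n\,\kappa^{-\frac{n^2}{n+1}}.
\]
\end{theorem}

Since $n^2/(n+1)=n-1+1/(n+1)$, the parabolic exponent is of strictly smaller order than the elliptic one. In this sense, time counts as a fraction $1/(n+1)$ of a space dimension.

For $0<p<1$ put
\begin{equation}\label{eq:mugamma}
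 \mu=\frac{3-p}{1-p},\qquad \gamma=\sqrt{\frac2{p(3-p)}}.
\end{equation}
Let $p_*\approx0.0285$ be the unique root in $(0,1)$ of $\gamma=5-5p+p^2$, and let $\kappa_*=2/p_*-1\approx69.1$.

\begin{theorem}[The line and the plane]\label{thm:exact}
For every $\kappa\ge1$,
\[
 \ep_1(\kappa)=\frac2{1+\sqrt\kappa}.
\]
In the plane, $\ep_2(\kappa)=2/(\kappa+1)$ for $1\le\kappa\le\kappa_*$. For $\kappa>\kappa_*$, the exponent $\ep_2(\kappa)$ is the unique $p\in(0,p_*)$ with
\begin{equation}\label{eq:planar}
 \kappa=\frac{2-p}{p}-\mu\Big(\gamma-\sqrt{2\mu(\gamma-1)}\Big)^2.
\end{equation}
It is then strictly less than $2/(\kappa+1)$, and $\ep_2(\kappa)\sim24\kappa^{-4/3}$ as $\kappa\to\infty$.
\end{theorem}

For $n\ge3$ we determine the order of $\ep_n$, but not its exact value.

\subsection{Loss of uniqueness in the plane}

Second derivative estimates also underlie the classical uniqueness theorems for measurable coefficients. The martingale problem for a bounded, uniformly elliptic operator $a:D^2$ is well posed if $n=1$, and if $n=2$ and $a$ does not depend on time \cite[Exercises 7.3.3 and 7.3.4]{SV}. Nadirashvili \cite{Nad} proved that uniqueness fails for $n\ge3$; see also Safonov \cite{Saf}. This leaves time-dependent coefficients in the plane, a case we have not found settled in the literature.

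\begin{theorem}[Non-uniqueness]\label{thm:nonunique}
There is a Borel field $a(x,t)$ of diagonal matrices on $\R^2\times[0,1]$, periodic in $x$, taking four values and satisfying $\frac15I\le a\le\frac{96}5I$, with the following properties.
\begin{enumerate}
\item There are two sequences of smooth periodic fields $\tilde a_k^\pm$, with the same bounds, that converge almost everywhere to $a$, and for which the solutions of
\[
 \partial_tv_k^\pm=\tilde a_k^\pm:D^2v_k^\pm,\qquad v_k^\pm(x,0)=x_1^2,
\]
converge uniformly to limits $v^\pm$ with $v^+(\cdot,1)\ge v^-(\cdot,1)+2$.
\item For every starting point in $\R^2$, the martingale problem for $a(\cdot,1-s):D^2$, $0\le s\le1$, has at least two solutions.
\end{enumerate}
\end{theorem}

In (1) we mean the solutions for which $v_k^\pm-x_1^2$ is periodic. We have not tried to minimize the ellipticity ratio $96$.

\subsection{The general mechanism}

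The lower bounds combine the vertex map of Krylov and Tso \cite{Krylov,Tso} with Mooney's global viewpoint \cite{Mooney}, and with the idea from \cite{NT} of integrating in the opening before optimizing over the Hessian. The result is a single function $U_p$ of the $n+1$ variables $(-u_t,\mu_1,\dots,\mu_n)$ that is affine in each of them. The same algebraic expression appears, for $p>1$, in the work of Chen, Trudinger, and Wang \cite{CTW} on the elliptic maximum principle.

The upper bounds use staircase laminates, in the tradition of \cite{Faraco,AFS,CTW}. Fast oscillation in time changes $u_t$ and leaves $D^2u$ almost fixed, so time is an additional direction of lamination. Theorem~\ref{thm:nonunique} uses the same observation within iterated homogenization, which is the approach of \cite{Nad,Saf}. We reduce it to an explicit finite lamination formula with two fixed points.

\subsection{Organization of the paper}

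Section~\ref{sec:contact} proves a global contact inequality, and Section~\ref{sec:opening} integrates it. Section~\ref{sec:laminates} constructs the laminates and completes the proof of Theorem~\ref{thm:order}. Sections~\ref{sec:low} and~\ref{sec:nonunique} prove Theorems~\ref{thm:exact} and~\ref{thm:nonunique}. The last section depends only on Lemma~\ref{lem:split}.

\section{Parabolic contact geometry and localization}\label{sec:contact}

\subsection{Regularization and localization}

\begin{lemma}[Reduction]\label{lem:reduction}
It suffices to prove $\mathsf E_q$ for supersolutions with $|u|\le1$ that are Lipschitz and semiconcave in $(x,t)$.
\end{lemma}

\begin{proof}
By homogeneity we may assume $|u|\le1$. The inf-convolutions
\[
 \min_{(y,s)\in\overline Q_1}\big\{u(y,s)+j|x-y|^2+j|t-s|^2\big\}
\]
are Lipschitz, semiconcave and bounded by $1$, and they converge uniformly to $u$. They are supersolutions at distance greater than $(2/j)^{1/2}$ from $\partial Q_1$; see \cite[Appendix]{CIL}. Composing them with parabolic dilations and time shifts that tend to the identity, we get supersolutions $u_j$ in all of $Q_1$ with the same properties.

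At a point of $Q_{1/2}$, supporting paraboloids of $u_j$ with bounded openings have bounded slopes. A subsequence therefore converges to a supporting paraboloid of $u$. Hence $\Th(u)\le\liminf_j\Th(u_j)$ in $Q_{1/2}$, and Fatou's lemma applies.
\end{proof}

Fix such a $u$, and let $\bar v=8(1+t-|x|^2)-2$. This is a supersolution, with $\bar v\ge2$ in $Q_{1/2}$ and $\bar v\le-2$ on the parabolic boundary of $Q_1$. Define
\[
 v=\min\{u,\bar v\}\ \text{ in }Q_1,\qquad
 v=\bar v\ \text{ elsewhere in }\R^n\times(-\infty,0].
\]
Then $v$ is a locally Lipschitz, semiconcave supersolution, and $v=u$ in $Q_{1/2}$.

Fix $\beta\ge1$. For $b\ge b_0:=32$, let $A_b$ be the set of $(x,t)\in Q_1$ such that, for some $\zeta\in\R^n$,
\[
 v(x',s)\ge v(x,t)+\zeta\cdot(x'-x)-\frac b2|x'-x|^2-\beta b(t-s)
 \quad\text{for }x'\in\R^n,\ s\le t.
\]
These sets are relatively closed and increase with $b$. The function
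\[
 \tau(x,t)=\inf\{b\ge b_0:(x,t)\in A_b\}
\]
satisfies $\{\tau\le b\}=A_b$, and $\Th(u)\le\beta\tau$ in $Q_{1/2}$.

For $z=(z_0,\dots,z_n)\in\R^{n+1}$ set
\[
 \cF(z)=z_0+\sum_{i=1}^n(z_i^+-\kappa z_i^-),
\]
and introduce the compact set
\[
 \cK_\beta=\big\{\xi\in[-1,\infty)^{n+1}:\cF(\beta\xi_0,\xi_1,\dots,\xi_n)\le0\big\}.
\]
By Alexandrov's theorem, $v$ is twice differentiable in $(x,t)$ almost everywhere. At such points let $\xi_0=-v_t/\beta$, and let $\xi_1,\dots,\xi_n$ be the eigenvalues of $D^2v$. The contact condition and \eqref{eq:super} give
\begin{equation}\label{eq:inK}
 \xi/\tau\in\cK_\beta\quad\text{almost everywhere in }\{\tau<\infty\}.
\end{equation}

\subsection{The contact inequality}

Write $J_b=\prod_{i=0}^n(1+\xi_i/b)$.

\begin{proposition}[Global contact inequality]\label{prop:contact}
For every $b\ge b_0$,
\begin{equation}\label{eq:contact}
 |\{\tau>b\}|\le\int_{\{\tau\le b\}}(J_b-1)+\frac{C(n)}b.
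\end{equation}
\end{proposition}

\begin{proof}
Define
\[
 m(y,t)=\min_{x\in\R^n}\Big\{v(x,t)+\frac b2|x-y|^2\Big\},\qquad
 H(y,t)=t-\frac{m(y,t)}{\beta b},
\]
and define $\bar H$ in the same way from $\bar v$. The minimizer for $\bar v$ is $x=y/(1-16/b)$, and $\partial_t\bar H=1-8/(\beta b)>0$. Since $v\le\bar v$, we have $H\ge\bar H$, with equality for $t\le-1$.

Fix $y$ with $|y|<1-16/b$, and consider the record times
\[
 T_y=\{t\in(-1,0):H(y,s)\le H(y,t)\text{ for all }s\le t\}.
\]
The running maximum of the Lipschitz function $H(y,\cdot)$ has derivative $\mathbf 1_{T_y}\partial_tH$ almost everywhere in $(-1,0)$. Therefore $\partial_tH\ge0$ almost everywhere on $T_y$, and
\begin{equation}\label{eq:record}
 \int_{T_y}\partial_tH(y,t)\dd t\ge H(y,0)-H(y,-1)\ge1-\frac8{\beta b}.
\end{equation}

Let $t\in T_y$, and let $x$ be a minimizer for $m(y,t)$. If $v(x,t)<\bar v(x,t)$, then $x\in B_1$. Otherwise $x$ is also the minimizer for $\bar v$, and again $x\in B_1$. For $s\le t$ the record property gives
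\[
 v(x',s)+\frac b2|x'-y|^2\ge m(y,s)\ge v(x,t)+\frac b2|x-y|^2-\beta b(t-s).
\]
Thus $x$ belongs to $E_t:=\{x:(x,t)\in A_b\}$.

The semiconcave function $v(\cdot,t)$ is supported from below by a paraboloid of opening $b$ at every point of $E_t$. It is therefore differentiable on $E_t$, and the map $\Phi_t(x)=x+Dv(x,t)/b$ is Lipschitz there, with approximate differential $I+D^2v/b\ge0$ almost everywhere. A detailed proof of these standard facts is contained in that of \cite[Proposition~3.2]{NT}.

For the minimizer above, $y=\Phi_t(x)$. Moreover, $s\mapsto v(x,s)+\frac b2|x-y|^2$ touches $m(y,\cdot)$ from above at $t$. Hence
\[
 \partial_tH(y,t)=1-\frac{v_t(x,t)}{\beta b}=1+\frac{\xi_0(x,t)}b
\]
whenever both derivatives exist. For almost every $t$ they exist for almost every relevant $y$, because $\Phi_t$ maps null sets to null sets. The area formula \cite[Section~3.3]{EG} now gives
\[
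 \int_{\{|y|<1-16/b,\ t\in T_y\}}\partial_tH(y,t)\dd y\le\int_{E_t}J_b\dd x.
\]
Integrating in $t$ and using \eqref{eq:record}, we obtain
\begin{equation}\label{eq:Jlower}
 \int_{A_b}J_b\ge\Big(1-\frac{16}b\Big)^n\Big(1-\frac8{\beta b}\Big)|Q_1|\ge|Q_1|-\frac{C(n)}b.
\end{equation}
Subtracting $|A_b|$ proves \eqref{eq:contact}.
\end{proof}

\section{Integration in the opening}\label{sec:opening}

\subsection{The potential}

Let $\sigma_j$ be the elementary symmetric polynomials in $n+1$ variables, with $\sigma_0=1$. For $0<p<1$ and $b>0$ define
\[
 U_p(\xi)=\sum_{j=0}^{n+1}\frac{\sigma_j(\xi)}{p-j},\qquad U_p(\xi,b)=b^pU_p(\xi/b).
\]
Both functions are affine in each coordinate of $\xi$, and
\begin{equation}\label{eq:Ub}
 \partial_bU_p(\xi,b)=b^{p-1}\prod_i\Big(1+\frac{\xi_i}b\Big)\ge0
 \qquad\text{if }\min_i\xi_i\ge-b.
\end{equation}
With $P(r)=\prod_i(1+r\xi_i)$, we also have
\begin{equation}\label{eq:Uint}
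 U_p(\xi)=\frac1p-\int_0^1r^{-p-1}\big(P(r)-1\big)\dd r.
\end{equation}
The next argument is that of \cite[Lemma~4.1]{NT}.

\begin{lemma}[Change of sign]\label{lem:sign}
Let $\min_i\xi_i=-1$ and $0<p<p'<1$. If $U_{p'}(\xi)\ge0$, then $U_p(\xi)>0$. Equivalently, if $U_p(\xi)\le0$, then $U_{p'}(\xi)<0$.
\end{lemma}

\begin{proof}
Since $P(1)=0$, integration by parts gives $pU_p(\xi)=-\int_0^1r^{-p}P'(r)\dd r$. If $P'\le0$ on $[0,1]$, this is positive for every $p$. Otherwise, as $P$ is log-concave on $[0,1)$, the derivative $P'$ changes sign exactly once, from positive to negative, at some $r_*\in(0,1)$. Then $\int_0^1(r_*/r)^pP'(r)\dd r$ is strictly increasing in $p$.
\end{proof}

\subsection{The moment estimate}

\begin{proposition}[Criterion]\label{prop:criterion}
Let $\beta\ge1$ and $0<p<1$. Suppose that $U_p(\xi)\ge0$ for all $\xi\in\cK_\beta$ with $\min_i\xi_i=-1$. Then $\ep_n(\kappa)\ge p$.
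\end{proposition}

\begin{proof}
Let $0<q<p$. Every nonzero $\xi\in\cK_\beta$ has a negative entry. With $b=-\min_i\xi_i\in(0,1]$, we have $\xi/b\in\cK_\beta$, so \eqref{eq:Ub} and Lemma~\ref{lem:sign} give
\[
 U_q(\xi)\ge b^qU_q(\xi/b)>0.
\]
Also $U_q(0)=1/q$. By compactness, $U_q\ge c>0$ on $\cK_\beta$.

Since $v$ is Lipschitz and semiconcave in $Q_1$, all the $\xi_i$ are bounded above by a constant $C_v$. Hence $J_b\le(1+C_v/b)^{n+1}$ on $A_b$, and \eqref{eq:Jlower} shows that $|\{\tau>b\}|=O(1/b)$. In particular, $\int_{Q_1}\tau^q<\infty$. Only the finiteness of this integral is used below.

Multiply \eqref{eq:contact} by $b^{q-1}$ and integrate over $[b_0,\infty)$. By \eqref{eq:inK}, $|J_b-1|\le C\tau/b$ for $b\ge\tau$, so Fubini's theorem applies. Moreover,
\[
 \int_\tau^\infty b^{q-1}(J_b-1)\dd b=\frac{\tau^q}q-U_q(\xi,\tau).
\]
We obtain
\[
 \frac1q\int_{Q_1}(\tau^q-b_0^q)\le\int_{Q_1}\Big(\frac{\tau^q}q-U_q(\xi,\tau)\Big)+C(n,q).
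\]
The integrals of $\tau^q/q$ cancel. By \eqref{eq:inK},
\[
 c\int_{Q_1}\tau^q\le\int_{Q_1}U_q(\xi,\tau)\le C(n,q).
\]
Since $\Th(u)\le\beta\tau$ in $Q_{1/2}$, Lemma~\ref{lem:reduction} gives $\mathsf E_q$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem~\ref{thm:order}]
Take $\beta=\kappa^{n/(n+1)}$, so that $\beta^n=\kappa^n/\beta=\kappa^{n^2/(n+1)}$. For $\xi\in\cK_\beta$ let $D=\prod_i(1+\xi_i^+)$.

If $\xi_1,\dots,\xi_n\ge0$, then $\xi_0\le0$ and $\sum_{i\ge1}\xi_i\le\beta$, so $D\le(2\beta)^n$. Otherwise at most $n-1$ of these entries are positive, each is at most $(n+1)\kappa$, and $\xi_0\le n\kappa/\beta$. In both cases
\[
 D\le(n+2)^n\kappa^{n^2/(n+1)}.
\]
By convexity, $P(r)\le\prod_i(1+r\xi_i^+)\le1+r(D-1)$ on $[0,1]$. So \eqref{eq:Uint} gives
\[
 U_p(\xi)\ge\frac1p-\frac{D-1}{1-p},
\]
which is nonnegative when $pD\le1$. Now apply Proposition~\ref{prop:criterion}.
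\end{proof}

\section{Space--time laminates}\label{sec:laminates}

\subsection{Splittings and their realization}

A \emph{box} is a product of $n+1$ bounded open intervals. A smooth function has \emph{jet} $z$ on a box if $-u_t=z_0$ and $D^2u=\operatorname{diag}(z_1,\dots,z_n)$ there. We identify $z$ with this pair. A \emph{splitting in direction $i$} is an identity $z=\theta z'+(1-\theta)z''$, with $0<\theta<1$, in which $z'$ and $z''$ differ from $z$ only in the coordinate $i$.

\begin{lemma}[Realization]\label{lem:split}
Suppose that $u$ has jet $z$ on a box $R$. Given a splitting of $z$ and $\eta>0$, there is $\phi\in C_c^\infty(R)$ with $|\phi|\le\eta$ such that:
\begin{enumerate}
\item in $R$, the pair $(-\partial_t,D^2)(u+\phi)$ stays within $\eta$ of the segment $[z',z'']$;
\item $u+\phi$ has jets $z'$ and $z''$ on two finite families of disjoint boxes in $R$, whose volumes are at least $(1-\eta)\theta|R|$ and $(1-\eta)(1-\theta)|R|$.
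\end{enumerate}
The same boxes can be used for two splittings with the same $i$ and $\theta$.
\end{lemma}

\begin{proof}
Let $\psi:\R\to[-\theta,1-\theta]$ be smooth and $1$-periodic with mean zero. Choose it equal to $1-\theta$ and to $-\theta$ on intervals of lengths close to $\theta$ and $1-\theta$, respectively. Let $\psi_1,\psi_2$ be periodic, with $\psi_1'=\psi_2''=\psi$. Take a cutoff $\chi\in C_c^\infty(R;[0,1])$ equal to $1$ on a box that nearly fills $R$. With $d=z_i'-z_i''$, put
\[
 \phi=-d\,\delta\,\psi_1(t/\delta)\chi\quad(i=0),\qquad
 \phi=d\,\delta^2\psi_2(x_i/\delta)\chi\quad(i\ge1).
\]
Then $(-\partial_t,D^2)(u+\phi)=z+d\chi\psi e_i+O(\delta)$, and the error vanishes on the box where $\chi=1$. Take $\delta$ small. The boxes depend only on $i,\psi,\chi$ and $\delta$.
\end{proof}

A \emph{laminate} with barycenter $z$ is a probability measure obtained from the Dirac mass at $z$ by finitely many splittings of atoms. If $f$ is affine in each coordinate, its mean under the laminate is $f(z)$.

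We call the laminate \emph{admissible} if $\cF\le0$ at every point occurring in its construction. Since $\cF$ increases in each coordinate, $\cF\le0$ then holds on all the splitting segments.

\begin{proposition}[Staircases]\label{prop:staircase}
Let $\rho>1$ and $p>0$. Let $\cD\subset\R^{n+1}$ be a finite set of points, each with a negative entry, and let $V:\cD\to\R$ be positive somewhere. Suppose that every $z\in\cD$ is the barycenter of an admissible laminate $\nu_z$ with
\begin{equation}\label{eq:staircase}
 \rho^p\sum_{z'\in\cD}\nu_z(\{\rho z'\})V(z')\ge V(z).
\end{equation}
Then $\ep_n(\kappa)\le p$.
\end{proposition}

\begin{proof}
Start from $z^*\in\cD$ with $V(z^*)>0$. Apply $\nu_{z^*}$, then apply the dilated laminates to the atoms in $\rho\cD$, and continue. By \eqref{eq:staircase}, after $k$ stages we have an admissible laminate that gives mass at least $c\rho^{-kp}$ to $\rho^k\cD$.

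Fix a box in $Q_{1/2}$ and a polynomial with jet $z^*$. Apply Lemma~\ref{lem:split} along the construction, each time inside the boxes already produced, with $\eta$ small depending on $k$. We get a smooth function $u_k$, bounded independently of $k$, with $\partial_tu_k-\Mm(D^2u_k)\ge-C\eta$. It has jets in $\rho^k\cD$ on a set of measure at least $c\rho^{-kp}$.

The function $u_k+C\eta t$ is a supersolution, and $\Th(u_k+C\eta t)\ge c\rho^k$ on that set. Hence $\mathsf E_q$ fails for every $q>p$.
\end{proof}

\subsection{A staircase with two regimes}

The construction keeps at least one spatial entry negative. While $z_0$ is negative, the other spatial entries are normally split at a low level $g$. After $z_0$ turns positive, they are split at a high level $h$ until all the entries are negative again.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:order}]
The one-dimensional example in Section~\ref{sec:line}, with dummy variables added, gives $\ep_n\le1$. So we may assume that $n\ge2$ and that $\kappa$ is large in terms of $n$. Set
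\[
 \alpha=2^{n+3},\quad \rho=\alpha^2,\quad \beta=\kappa^{\frac n{n+1}},\quad
 g=\frac\beta n,\quad h=\frac\kappa{n\rho},\quad \omega=\frac h\beta.
\]
For large $\kappa$ we have $h\ge\omega\ge\rho$ and $g<h$.

Write $z=(z_0,\hat z)$. Let $\cD$ consist of the points of the following three types for which $\hat z$ has at least one entry equal to $-1$:
\[
\begin{array}{llll}
 \text{(L)}& z_0=-\beta,& \hat z\in\{-1,g\}^n,& \Gamma=1;\\
 \text{(H)}& z_0=-\beta,& \hat z\in\{-1,h\}^n\text{ with some entry }h,\quad& \Gamma=\omega;\\
 \text{(T)}& z_0=h,& \hat z\in\{-1,h\}^n,& \Gamma=\alpha\omega.
\end{array}
\]
Give each point the weight $W=\Gamma\Pi$, where $\Pi(z)=\prod_{i\ge1}(2+z_i)$.

\emph{The laminate $\nu_z$.} First split $z_0$ into $-\rho\beta$ and $\rho h$. Then proceed in one of two ways.
\begin{enumerate}
\item[(a)] If $z$ has type (L) and the outcome is $-\rho\beta$, split each spatial entry into $-\rho$ and $\rho g$.
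\item[(b)] In all other cases, split the spatial entries one at a time into $-\rho$ and $\rho h$, leaving for last an entry equal to $-1$. Omit this last splitting if all the other spatial entries have become $\rho h$.
\end{enumerate}
In (a), $\cF\le-\rho\beta+n\rho g=0$. In the first splitting and in (b), some spatial entry is always at most $-1$, so $\cF\le n\rho h-\kappa=0$. Thus $\nu_z$ is admissible.

Write the atoms as $\rho z'$. Then $z'\in\cD$, with two kinds of exceptions, which we call \emph{stopped}. In (a), all spatial entries may be positive, and we then set $\Gamma=1$. In (b), the last splitting may be omitted, and we then set $\Gamma=\omega$. The weight of a stopped atom is at least
\[
 \min\{g^n,\omega h^{n-1}\}\ge W_*:=(n\rho)^{-n}\kappa^{n^2/(n+1)}.
\]

\emph{The mean weight.} Let $\mathbb E$ denote the mean under $\nu_z$. We claim that
\begin{equation}\label{eq:drift}
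 \mathbb E\,W(z')\le\tfrac12W(z)+\rho.
\end{equation}
The function $\Pi$ is affine in each coordinate. So, conditionally on either outcome of the first splitting, the mean of $\Pi(z')$ is
\[
 \bar\Pi:=\prod_{i\ge1}\Big(2+\frac{z_i}\rho\Big)
 \le2^n+\frac1\rho\prod_{i\ge1}(2+z_i^+)\le2^n+\frac{2^n}\rho\Pi(z).
\]
The outcome $\rho h$ has probability at most $1/\omega$ if $z_0=-\beta$, and at most $1/\rho+1/\omega\le2/\rho$ if $z_0=h$. After this outcome, $\Gamma(z')\le\alpha\omega$. After the other outcome, $\Gamma(z')=1$ in (a) and $\Gamma(z')\le\omega$ in (b). There are three cases.
\begin{itemize}
\item For type (L), $\mathbb EW(z')\le(1+\alpha)\bar\Pi\le\rho+\frac12\Pi(z)$.
\item For type (H), $\Pi(z)\ge h\ge\rho$, so $\bar\Pi\le2^{n+1}\Pi(z)/\rho$. Hence
\[
 \mathbb EW(z')\le(\omega+\alpha)\bar\Pi\le\tfrac12\omega\Pi(z).
\]
\item For type (T), $\Pi(z)\ge1$, so $\bar\Pi\le2^{n+1}\Pi(z)$. Hence
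\[
 \mathbb EW(z')\le\omega(1+2\alpha/\rho)\bar\Pi\le2^{n+2}\omega\Pi(z)=\tfrac12\alpha\omega\Pi(z).
\]
\end{itemize}
This proves \eqref{eq:drift}.

\emph{Conclusion.} For large $\kappa$ we have $W_*\ge2\rho$. Define $p$ by $\rho^p(1-\rho/W_*)=1$, so that $\rho^p\le2$ and $p\le C_n/W_*$.

The function $V=1-W/W_*$ is positive at $(-\beta,-1,\dots,-1)$ and nonpositive at stopped atoms. By \eqref{eq:drift}, the left side of \eqref{eq:staircase} is therefore at least
\[
 \rho^p\,\mathbb EV(z')\ge\rho^p\Big(1-\frac\rho{W_*}-\frac{W(z)}{2W_*}\Big)\ge V(z).
\]
Proposition~\ref{prop:staircase} gives $\ep_n(\kappa)\le p\le C_n\kappa^{-n^2/(n+1)}$.
\end{proof}

\section{The line and the plane}\label{sec:low}

This section proves Theorem~\ref{thm:exact}.

\subsection{The line}\label{sec:line}

Take $\beta=\sqrt\kappa$. If one coordinate of $\xi\in\cK_\beta$ equals $-1$, the other, $\xi'$, is at most $\beta=\kappa/\beta$. Moreover,
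\[
 U_p(\xi)=\frac1{1-p}\Big(\frac1p-\frac{\xi'}{2-p}\Big).
\]
This is nonnegative for $p<2/(1+\beta)$, so Proposition~\ref{prop:criterion} gives the lower bound.

For the upper bound, start from $z=(-\beta,-1)$. Split $z_0$ into $-\rho\beta$ and $\kappa$. After the first of these outcomes, split $z_1$ into $-\rho$ and $\rho\beta$. This laminate is admissible, and the mass of $\rho z$ is
\[
 \frac{\kappa+\beta}{\kappa+\rho\beta}\cdot\frac{\rho\beta+1}{\rho\beta+\rho}
 =1-\frac{2(\rho-1)}{1+\beta}+O\big((\rho-1)^2\big).
\]
Apply Proposition~\ref{prop:staircase} with $\cD=\{z\}$ and $V=1$, and let $\rho\downarrow1$.

\subsection{The plane: lower bound}

If one coordinate of $\xi\in\R^3$ is $-1$ and the others are $\xi',\xi''$, direct expansion gives, in the notation \eqref{eq:mugamma},
\begin{equation}\label{eq:face}
 U_p(\xi)=\frac{\mu^2}{(2-p)(3-p)}\Big[\gamma^2-\Big(1+\frac{\xi'}\mu\Big)\Big(1+\frac{\xi''}\mu\Big)\Big].
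\end{equation}

Since $\mu(\gamma^2-1)=(2-p)/p$, the inequality $\gamma^2>2\mu(\gamma-1)$ is equivalent to $\gamma>5-5p+p^2$. That in turn is equivalent to
\[
 f(p):=p(3-p)(5-5p+p^2)^2<2.
\]
The function $f$ is strictly log-concave on $(0,1]$, with $f(0)=0$, $f(0.03)>2$ and $f(1)=2$. Thus $p_*$ is well defined, $p_*<0.03$, and the inequality holds exactly for $p<p_*$.

Define
\[
 \beta=\min\{\gamma^2,\,2\mu(\gamma-1)\},\qquad
 K(p)=\mu\big(2\gamma\sqrt\beta-1-\beta\big)=\frac{2-p}p-\mu\big(\gamma-\sqrt\beta\big)^2.
\]
Then $K(p)=(2-p)/p$ for $p\ge p_*$, while for $p<p_*$ it is the right side of \eqref{eq:planar}. We claim that
\begin{equation}\label{eq:lowerplane}
 \ep_2(\kappa)\ge p\quad\text{whenever }1\le\kappa\le K(p).
\end{equation}
By monotonicity in $\kappa$, we may take $\kappa=K(p)$. The computations below also show that $\beta\ge1$ and $K(p)>1$.

Let $\xi\in\cK_\beta$ have a coordinate equal to $-1$. If that coordinate is spatial, the other two satisfy $\beta\xi'+\xi''\le\kappa$ or $\beta\xi'+\kappa\xi''\le\kappa$. If it is $\xi_0$, they satisfy, up to order, $\xi'+\xi''\le\beta$ or $\xi'+\kappa\xi''\le\beta$.

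Under a constraint $l'\xi'+l''\xi''\le l$, the arithmetic--geometric mean inequality bounds the product in \eqref{eq:face} by $(l'+l''+l/\mu)^2/(4l'l'')$. By Proposition~\ref{prop:criterion}, it therefore suffices to check
\[
\begin{array}{llll}
 \text{(i)}& 1+\beta+\kappa/\mu\le2\gamma\sqrt\beta,\qquad&
 \text{(ii)}& \kappa+\beta+\kappa/\mu\le2\gamma\sqrt{\kappa\beta},\\
 \text{(iii)}& 2+\beta/\mu\le2\gamma,&
 \text{(iv)}& 1+\kappa+\beta/\mu\le2\gamma\sqrt\kappa.
\end{array}
\]
Inequalities (i) and (iii) hold by definition. Inequality (ii) follows from (i) provided that $\sqrt\kappa\le\beta+\kappa/\mu$.

If $p\ge p_*$, then $\mu=(3\kappa+1)/(\kappa-1)$ and $\beta=\gamma^2=(\kappa+1)^2/(3\kappa+1)$. In this case
\[
 \beta+\frac\kappa\mu-\sqrt\kappa=\frac{(\sqrt\kappa-1)^2(2\kappa+\sqrt\kappa+1)}{3\kappa+1}\ge0.
\]
Inequality (iv) reduces to $\kappa(5\kappa+3)^2\le(3\kappa+1)^3$. The difference of the two sides is $(\kappa-1)^2(2\kappa+1)\ge0$.

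If $p<p_*$, then $3<\mu<3.07$ and $\gamma>4.7$, so $\beta>22$. The definition of $K$ gives
\[
 \beta\le1+\kappa/\mu\le\gamma^2.
\]
Hence $\kappa>63$, and so $\kappa/\mu\ge\sqrt\kappa$. Finally,
\[
 1+\kappa+\frac\beta\mu\le\frac43+\frac{10}9\kappa\le1.14\,\kappa\le\frac{2\kappa}{\sqrt\mu}\le2\gamma\sqrt\kappa.
\]
This proves \eqref{eq:lowerplane}.

\subsection{The plane: upper bound}

The stationary example of \cite[Remark~3.3]{ASS} gives $\ep_2(\kappa)\le2/(\kappa+1)$. Together with \eqref{eq:lowerplane}, this settles the range $\kappa\le\kappa_*$. We now show that
\begin{equation}\label{eq:upperplane}
 \ep_2(\kappa)\le p\quad\text{whenever }p<p_*\text{ and }\kappa>K(p).
\end{equation}
Set
\[
 g=\frac\beta2=\mu(\gamma-1),\qquad
 h_0=\mu\big(\gamma\sqrt\beta-\beta\big),\qquad
 h_1=\mu\big(\gamma\sqrt\beta-1\big).
\]
Then $h_0>0$, $g\le h_1$ and $h_0+h_1=K(p)$. By \eqref{eq:face}, $U_p$ vanishes at $(-1,g,g)$ and at $(h_0/\beta,h_1,-1)$.

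Fix $p'\in(p,1)$ and let $V(z)=U_{p'}(z_0/\beta,z_1,z_2)$. By Lemma~\ref{lem:sign}, $V$ is negative at $(-\beta,g,g)$ and at $(h_0,h_1,-1)$. Choose $\rho>1$ so close to $1$ that
\[
 \rho K(p)\le\kappa,\qquad V(h_0,h_1,-1/\rho)<0.
\]
Let
\[
 \cD=\{(-\beta,-1,-1),\ (-\beta,g,-1),\ (-\beta,-1,g),\ (h_0,-1,-1)\}.
\]
By \eqref{eq:face}, $V$ is positive at the first of these points.

For $z\in\cD$, split $z_0$ into $-\rho\beta$ and $\rho h_0$. After the outcome $-\rho\beta$, split both spatial entries into $-\rho$ and $\rho g$. After the outcome $\rho h_0$, split them one at a time into $-\rho$ and $\rho h_1$, leaving an entry $-1$ for last and stopping at the first positive outcome.

This laminate is admissible because $2g=\beta$ and $\rho(h_0+h_1)\le\kappa$. Its atoms $\rho z'$ either have $z'\in\cD$ or are, up to exchanging the spatial entries, among
\[
 \rho(-\beta,g,g),\qquad\rho(h_0,h_1,-1),\qquad\rho(h_0,h_1,-1/\rho).
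\]
For these three atoms $V(z')<0$. Put $\xi=(z_0/\beta,z_1,z_2)$. Since $V$ is affine in each coordinate, the left side of \eqref{eq:staircase}, with exponent $p'$, is at least $U_{p'}(\xi,\rho)$. By \eqref{eq:Ub}, this is at least $U_{p'}(\xi,1)=V(z)$. So $\ep_2(\kappa)\le p'$, and letting $p'\downarrow p$ proves \eqref{eq:upperplane}.

Statements \eqref{eq:lowerplane} and \eqref{eq:upperplane} force $K$ to be nonincreasing on $(0,p_*)$. It is analytic there and tends to $\kappa_*$ as $p\uparrow p_*$. As $p\downarrow0$,
\[
 K(p)\sim(6\gamma)^{3/2}\sim(24/p)^{3/4}.
\]
Hence $K$ is a strictly decreasing bijection from $(0,p_*)$ onto $(\kappa_*,\infty)$, and $\ep_2$ is its inverse. Since $K(p)<(2-p)/p$ on this interval, the remaining assertions of Theorem~\ref{thm:exact} follow. \qed

\section{Non-uniqueness in two space dimensions}\label{sec:nonunique}

\subsection{Laminating the operator}

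Let $n=2$. To a vector $\ba=(\ba_0,\ba_1,\ba_2)$ with positive entries we associate the coefficient matrix
\[
 [\ba]=\operatorname{diag}(\ba_1/\ba_0,\ \ba_2/\ba_0).
\]
A function with jet $z$ solves $u_t=[\ba]:D^2u$ exactly when $\ba\cdot z=0$.

We say that $\ba$ is the \emph{$(i,\theta)$-mixture} of $\ba'$ and $\ba''$ if
\[
 \frac{\ba}{\ba_i}=\theta\frac{\ba'}{\ba_i'}+(1-\theta)\frac{\ba''}{\ba_i''}.
\]
Suppose that this holds and that $\ba\cdot z=0$. Change the coordinate $i$ of $z$ to obtain $z',z''$ with $\ba'\cdot z'=\ba''\cdot z''=0$. The mixture identity then gives $z=\theta z'+(1-\theta)z''$. Thus every mixture of operators induces a splitting of the jets of solutions.

For any positive vector $\ell$, the vector $\ba+\ba_i\ell$ is the $(i,\theta)$-mixture of $\ba$ and $\ell$ with $\theta=1/(1+\ell_i)$. This fraction does not depend on $\ba$.

\subsection{A formula with two fixed points}

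Take
\[
 \ba^+=(1,3,1),\qquad \ba^-=(1,1,3),\qquad
 \ell=\big(1,\tfrac{96}5,\tfrac15\big),\qquad \ell'=\big(5,\tfrac{17}8,\tfrac{11}4\big).
\]
Define $\bb^\pm=\ba^\pm+\ba_1^\pm\ell$ and $\bc^\pm=\bb^\pm+\bb_2^\pm\ell'$. Explicitly,
\[
 \bb^+=\big(4,\tfrac{303}5,\tfrac85\big),\quad
 \bb^-=\big(2,\tfrac{101}5,\tfrac{16}5\big),\quad
 \bc^+=(12,64,6),\quad \bc^-=(18,27,12).
\]
Let a star denote the exchange of the two spatial entries, so that $(\ba^\mp)^*=\ba^\pm$. We have
\[
 \tfrac12\big(1,\tfrac{16}3,\tfrac12\big)+\tfrac12\big(1,\tfrac23,\tfrac32\big)=(1,3,1).
\]
This identity and its mirror image give the first line of the following table. The other lines hold by construction.
\begin{equation}\label{eq:tree}
\begin{array}{c|c|c}
 \text{vector}&\text{is the mixture of}&(i,\theta)\\ \hline
 \ba^\pm&\bc^\pm\text{ and }(\bc^\mp)^*&(0,\,1/2)\\
 \bc^\pm&\bb^\pm\text{ and }\ell'&(2,\,4/15)\\
 \bb^\pm&\ba^\pm\text{ and }\ell&(1,\,5/101)\\
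 (\bc^\mp)^*&(\bb^\mp)^*\text{ and }(\ell')^*&(1,\,4/15)\\
 (\bb^\mp)^*&\ba^\pm\text{ and }\ell^*&(2,\,5/101)
\end{array}
\end{equation}
Thus $\ba^\pm$ is an iterated mixture of the four vectors $\ell,\ell^*,\ell',(\ell')^*$ and of $\ba^\pm$ itself, which occupies a volume fraction $4/303$. The directions, the fractions and the four vectors are the same for both signs.

The four matrices $[\ell],[\ell^*],[\ell'],[(\ell')^*]$ will be the values of $a$. They lie between $\frac15I$ and $\frac{96}5I$, and so do $[\ba^\pm]$.

\subsection{Proof of Theorem~\ref{thm:nonunique}}

Let $R_0=(0,1)^2\times(0,1)$. Norms below are taken over $R_0$, and fields on $R_0$ are extended periodically in $x$.

\emph{Step 1: a stability estimate.} Let $\tilde a$ be smooth, with $\frac15I\le\tilde a\le\frac{96}5I$. Let $w$ be smooth and periodic in $x$, with $w(\cdot,0)=0$. Then
\begin{equation}\label{eq:krylov}
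 \|w\|_{L^\infty}\le C_0\|w_t-\tilde a:D^2w\|_{L^3},
\end{equation}
where $C_0$ is an absolute constant.

To see this, recall the maximum principle of Krylov and Tso \cite{Krylov,Tso}. In a bounded cylinder in $\R^{2+1}$, the supremum of a function $w$ exceeds its supremum on the parabolic boundary by at most $C\|(w_t-\tilde a:D^2w)^+\|_{L^3}$. Apply it in $B_{\sqrt{160}}(x_0)\times(0,1)$ to
\[
 \pm w-\frac{\|w\|_{L^\infty}}{160}\big(|x-x_0|^2+80t\big).
\]
This gives $|w(x_0,t)|\le\frac12\|w\|_{L^\infty}+C\|w_t-\tilde a:D^2w\|_{L^3}$, and \eqref{eq:krylov} follows.

Fix $\epsilon>0$ with $(1+2C_0)\epsilon\le1$.

\emph{Step 2: the coefficients.} The polynomials
\[
 u_0^+=x_1^2+6t,\qquad u_0^-=x_1^2+2t
\]
solve $u_t=[\ba^\pm]:D^2u$. We construct nested sets $\Omega_k$, starting from $\Omega_0=R_0$, each a finite union of disjoint boxes. We also construct functions $u_k^\pm\in u_0^\pm+C_c^\infty(R_0)$, and we define $a$ on $R_0\setminus\Omega_k$. Writing
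\[
 a_k^\pm=a\ \text{ in }R_0\setminus\Omega_k,\qquad a_k^\pm=[\ba^\pm]\ \text{ in }\Omega_k,
\]
we require the following.
\begin{itemize}
\item On each box of $\Omega_k$, the function $u_k^\pm$ has a constant jet orthogonal to $\ba^\pm$.
\item $|\Omega_k|\le2^{-k}$.
\item $\|u_k^\pm-u_0^\pm\|_{L^\infty}<\epsilon$ and $\|\partial_tu_k^\pm-a_k^\pm:D^2u_k^\pm\|_{L^3}<\epsilon$.
\end{itemize}

Suppose that stage $k$ is complete. In each box of $\Omega_k$, apply Lemma~\ref{lem:split} along the table \eqref{eq:tree}, using the same boxes for both signs. The modified functions are $u_{k+1}^\pm$.

On the final boxes that carry one of $\ell,\ell^*,\ell',(\ell')^*$, let $a$ be the corresponding matrix. Both functions solve the equation exactly there. The final boxes that carry $\ba^\pm$ form $\Omega_{k+1}$. On the rest of $\Omega_k$, let $a=[\ell]$.

This remainder has measure $O(\eta)$. On it, $\partial_tu_{k+1}^\pm$ and $D^2u_{k+1}^\pm$ are bounded independently of $\eta$. Nothing changes outside $\Omega_k$. Hence all the requirements hold at stage $k+1$ if $\eta$ is small enough.

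This defines $a$ outside a null set, on which we put $a=[\ell]$. Both sequences $a_k^\pm$ converge to $a$ almost everywhere and in $L^3$.

\emph{Step 3: two limits.} Mollify $a_k^\pm$ to obtain smooth periodic fields $\tilde a_k^\pm$ with the same bounds. Choose them so close to $a_k^\pm$ that
\[
 \|\tilde a_k^\pm-a_k^\pm\|_{L^3}\le2^{-k},\qquad
 \|\partial_tu_k^\pm-\tilde a_k^\pm:D^2u_k^\pm\|_{L^3}\le2\epsilon.
\]
Then $\tilde a_k^\pm\to a$ almost everywhere and in $L^3$. Applying \eqref{eq:krylov} to $v_k^\pm-u_k^\pm$ gives $|v_k^\pm-u_0^\pm|\le1$. Consequently,
\begin{equation}\label{eq:gap}
 v_k^+(x,1)\ge x_1^2+5,\qquad v_k^-(x,1)\le x_1^2+3.
\end{equation}
The periodic functions $v_k^\pm-x_1^2$ solve equations with bounded right-hand sides, and they are bounded by $Ct$. By the Krylov--Safonov H\"older estimate \cite{KS}, they are equicontinuous. Passing to a subsequence proves (1).

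\emph{Step 4: two diffusions.} Fix $x\in\R^2$. Let $\mathbb P_k^\pm$ be the law of the diffusion $X_s=(X_s^1,X_s^2)$, $0\le s\le1$, started at $x$, with generator $\tilde a_k^\pm(\cdot,1-s):D^2$. It\^o's formula and \eqref{eq:krylov} give
\begin{equation}\label{eq:occupation}
 \mathbb E_k^\pm\big[(X_1^1)^2\big]=v_k^\pm(x,1),\qquad
 \mathbb E_k^\pm\int_0^1f(X_s,1-s)\dd s\le C_0\|f\|_{L^3}
\end{equation}
for smooth periodic $f\ge0$.

The coefficients are uniformly bounded, so these laws are tight and have bounded fourth moments. Let $\mathbb P^\pm$ be subsequential limits. The second bound in \eqref{eq:occupation} passes to $\mathbb P^\pm$, and it extends to periodic Borel functions $f\ge0$.

Consider the martingale identity under $\mathbb P_k^\pm$ for a test function in $C_c^\infty(\R^2)$. Replace $\tilde a_k^\pm$ in it by the fixed continuous field $\tilde a_j^\pm$. By \eqref{eq:occupation}, the error is at most $C\|\tilde a_k^\pm-\tilde a_j^\pm\|_{L^3}$. Let $k\to\infty$ and then $j\to\infty$. It follows that both $\mathbb P^+$ and $\mathbb P^-$ solve the martingale problem for $a(\cdot,1-s):D^2$.

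By \eqref{eq:gap} and \eqref{eq:occupation}, the second moments of $X_1^1$ under these two laws differ by at least $2$. Hence $\mathbb P^+\ne\mathbb P^-$, which proves (2). \qed

\end{document}
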